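\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\ball}{\mathbf{U}}
\newcommand{\cc}{\check{\mathscr{C}}}
\newcommand{\mr}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On the existence of Lipschitz solutions to the sliding Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
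\maketitle

\begin{abstract}
We solve David's sliding Plateau problem for smooth oriented boundaries in codimension one, in every dimension $d\geq 3$. If the boundary $\Gamma\subseteq\R^{d+1}$ is connected, a single Lipschitz mapping which fixes $\Gamma$ sends every set spanning $\Gamma$ onto a spanning set of least Hausdorff measure. For any number of boundary components, the least measure is attained by a Lipschitz image of any connected oriented manifold with that boundary. The same image solves the Plateau problem with singular homology and carries a size minimizing integral current.
\end{abstract}

\section{Introduction and notation}

Plateau's problem asks for a surface of least area with a prescribed boundary, and each meaning of the word surface gives a different problem. Douglas \cite{Douglas} and Rad\'o \cite{Rado} used mappings of the disc. Federer and Fleming \cite{FF} used integral currents. To model soap films one minimizes the size of a current, which ignores multiplicities; Morgan \cite{Morgan} found minimizers when the boundary lies on the boundary of a convex body. Reifenberg \cite{Reifenberg} used compact sets and a spanning condition in \v{C}ech homology, and Fang \cite{Fang16} proved that this problem is solvable for every coefficient group. Fang, Feuvrier and Liu \cite{FFL} showed that the infimum does not change if \v{C}ech homology is replaced by singular homology or by integral currents. They left open whether it is attained in these classes.

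David \cite{David14,David18} proposed a formulation which asks for more. Let $\Gamma$ be the boundary and $E_0$ a compact initial set. A \emph{sliding deformation} of $E_0$ is a continuous family of mappings $g_t:E_0\to\R^n$, $0\leq t\leq1$, such that
\[
g_0=\id,\qquad g_t(E_0\cap\Gamma)\subseteq\Gamma\ \text{ for all }t,\qquad g_1\text{ is Lipschitz}.
\]
The \emph{sliding Plateau problem} is to minimize the Hausdorff measure $\HM^d(g_1(E_0))$. Minimizing sequences are known to produce sliding minimal sets in the limit \cite{DGM,DDG}. The missing step is to show that such a limit is again a deformation of $E_0$. The usual approach is to describe the singularities well enough to retract a neighborhood onto the limit. It works for $d=2$, $n=3$ when the boundary is a smooth surface, by Fang's boundary regularity theorem \cite{Fang21}. No such description is available for $d\geq3$. Even for a wire in $\R^3$, the classification of boundary cones containing the wire is recent \cite{DG}.

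In this paper we solve the problem in codimension one without describing the singularities. Throughout, $d\geq3$, $n=d+1$, and $\Gamma\subseteq\R^n$ is a smooth compact oriented submanifold of dimension $d-1$ without boundary. A compact set $E\supseteq\Gamma$ \emph{spans} $\Gamma$ if the fundamental class of $\Gamma$ vanishes in the \v{C}ech homology group $\check H_{d-1}(E;\Z)$. Equivalently, $E$ meets every loop which has nonzero linking number with $\Gamma$. We denote by $\cc(\Gamma)$ the collection of these sets, and put
\[
\mu(\Gamma)=\inf\{\HM^d(E):E\in\cc(\Gamma)\}.
\]

\begin{theorem}\label{thm:sliding}
Suppose that $\Gamma$ is connected. There is a Lipschitz mapping $F:\R^n\to\R^n$ such that
\[
F|_\Gamma=\id\quad\text{and}\quad\HM^d(F(\R^n))=\mu(\Gamma).
\]
For every $E_0\in\cc(\Gamma)$, the deformation $g_t=(1-t)\id+tF$ solves the sliding Plateau problem with initial set $E_0$, and the minimum is $\mu(\Gamma)$.
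\end{theorem}

No regularity is required of $E_0$. In the next theorem $\Gamma$ may have several components.

\begin{theorem}\label{thm:param}
Let $K$ be a smooth compact connected oriented $d$-manifold, and let $z:\partial K\to\Gamma$ be an orientation preserving diffeomorphism. Then $z$ has a Lipschitz extension $f:K\to\R^n$ such that
\[
\HM^d(f(K))=\mu(\Gamma)\leq\HM^d(g(K))
\]
for every continuous $g:K\to\R^n$ whose restriction to $\partial K$ is homotopic to $z$ within $\Gamma$. In particular, the sliding Plateau problem has a solution whenever $E_0$ is a smooth compact connected oriented hypersurface with boundary $\Gamma$.
\end{theorem}

Every $\Gamma$ bounds such a manifold $K$. Hence the problems compared in \cite{FFL} have a common solution.

\begin{corollary}\label{co:all}
The set $f(K)$ has least measure among the compact sets in which $\Gamma$ bounds in singular homology with integer coefficients. The current $f_\sharp[K]$ has least size among the integral currents with boundary $\Gamma$.
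\end{corollary}

Our method does not cover $d=2$, higher codimension, or initial sets which span $\Gamma$ only modulo an integer.

The closest earlier results are those of White \cite{White83,White84}. For area counted with multiplicity and $d\geq3$, he used the Hurewicz theorem to reduce the mapping problem to the homological one. He obtained Lipschitz minimizers when the minimizing current is sufficiently regular. We use the same reduction, and, as in his work, the image of our mapping is a homological minimizer together with a null set. There are two further difficulties. The multiplicities of the sheets have no a priori bound, and the minimizer may have infinite topology.

For the first difficulty we describe spanning sets by liftings of a circle valued mapping, in the spirit of Brakke \cite{Brakke}. A lifting with least jump set need not have bounded variation in general \cite{BMS}. The danger here is a thin region which spirals around $\Gamma$ and raises the multiplicity at each turn. One turn has at least $2\pi$ times the area of a cross section, and this constant is large enough to make cutting the spiral profitable. Our competitors refine the truncations of Morgan \cite{Morgan} and the averaging of D\'avila and Ignat \cite{DI}.

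For the second difficulty we add infinitely many shrinking spheres, with control on the Lipschitz constant. Infinite sums of spheres are familiar in topology \cite{EK,Melikhov}. Lipschitz mappings built on nested cubes appear in the work of Kaufman \cite{Kaufman} and of Wenger and Young \cite{WY}. We choose the nesting so that the boundaries are small, as for the cubes of Christ \cite{Christ}.

The paper is organized as follows. Section 2 collects properties of a \v{C}ech minimizer, and Section 3 bounds its multiplicities. In Section 4 we cut it into polyhedral chains indexed by a tree. Section 5 assembles these into Lipschitz mappings, and the theorems are proved in Section 6. We write $\ball(x,r)$ for an open ball, $|X|$ for Lebesgue measure and $\Per$ for perimeter. For a cube $P$, the concentric cube dilated by $\lambda$ is denoted by $\lambda P$. A set is \emph{negligible} if its $\HM^d$ measure is zero.

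\section{\v{C}ech minimizers}

Put $r_\Gamma(x)=\dist(x,\Gamma)$. The linking number with $\Gamma$ is a class in $H^1(S^n\setminus\Gamma;\Z)$, which we represent by a smooth mapping $v$ to $\R/\Z$. It has degree one on small normal circles. After a homotopy, we may assume that $v=0$ near infinity, and that near $\Gamma$ the function $2\pi v$ is the polar angle for an orthonormal framing of the normal bundle. Then $\nabla v$ has bounded support, and
\begin{equation}\label{eq:v}
|\nabla v|\leq\frac1{2\pi r_\Gamma}+C,\qquad\int_{\ball(x,r)}|\nabla v|\leq Cr^d.
\end{equation}
A \emph{lifting} on an open set is a continuous real function which equals $v$ modulo $1$.

\begin{lemma}\label{le:span}
A compact set $E\supseteq\Gamma$ spans $\Gamma$ if and only if there is a lifting on $\R^n\setminus E$.
\end{lemma}
\begin{proof}
By the continuity of \v{C}ech homology, $E$ spans $\Gamma$ if and only if $\Gamma$ bounds in every polyhedral neighborhood $U$ of $E$. Alexander duality identifies $H_{d-1}(U)$ with $\operatorname{Hom}(H_1(S^n\setminus U),\Z)$, and the class of $\Gamma$ with the linking number. Thus $E$ spans $\Gamma$ exactly when $v$ has degree zero along every loop in $\R^n\setminus E$.
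\end{proof}

By the main theorem of \cite{Fang16}, there is $E\in\cc(\Gamma)$ with $\HM^d(E)=\mu(\Gamma)<\infty$. A closed negligible set does not disconnect a ball, so a lifting extends across any ball in $\R^n\setminus\Gamma$ in which $E$ is negligible. We may therefore assume that $M=E\setminus\Gamma$ is contained in the support of $\HM^d\mr E$. We fix this set $E$ for the rest of the paper. We also fix a lifting $\varphi$ on $\R^n\setminus E$ which vanishes near infinity.

Lipschitz deformations supported away from $\Gamma$ preserve $\cc(\Gamma)$. So $M$ is a reduced Almgren minimal set in $\R^n\setminus\Gamma$. We use the following standard facts about such sets; see \cite{Almgren,DS} and \cite[Sections 2--4]{David09}.
\begin{itemize}
\item They are rectifiable and stationary. Their measure in $\ball(x,r)$ is at least $cr^d$, if $x$ belongs to the set and $\ball(x,2r)$ lies in the domain.
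\item A sequence of them in a ball has a subsequence which converges locally in Hausdorff distance to a reduced minimal set, with weak convergence of the measures.
\item By Allard's theorem \cite{Allard}, if the density ratio in a ball centered on the set is close enough to $1$, then in a smaller ball the set is a smooth graph with scale invariant bounds.
\end{itemize}

Let $\rho(x)$ be the supremum of the radii $r\leq1$ with the following property. The ball $\ball(x,r)$ misses $\Gamma$, and $E\cap\ball(x,r)$ is either empty or the zero set of a $C^2$ function $\zeta$ on this ball with $|\nabla\zeta|=1$ and $|\nabla^2\zeta|\leq1/r$. If there is no such radius we put $\rho(x)=0$. The function $\rho$ is $1$-Lipschitz, and
\begin{equation}\label{eq:rho}
\min\{1,\dist(x,E)\}\leq\rho(x)\leq\min\{1,r_\Gamma(x)\}.
\end{equation}
We put $\Sigma=\{\rho=0\}$. Then $\Gamma\subseteq\Sigma\subseteq E$, and $E\setminus\Sigma$ is a smooth hypersurface.

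\begin{lemma}\label{le:cover}
There are $C$ and $\delta_0\in(0,1)$ such that, for $x\in\R^n$ and $0<t\leq r\leq1$,
\begin{enumerate}
\item[(1)] $E\cap\ball(x,r)$ is covered by $C(r/t)^d$ balls of radius $t$;
\item[(2)] $\{\rho\leq t\}\cap\ball(x,r)$ is covered by $C(r/t)^{d-\delta_0}$ balls of radius $t$.
\end{enumerate}
In particular, $\Sigma$ is negligible.
\end{lemma}
\begin{proof}
By \eqref{eq:v} and the coarea formula, some level set of $v$ has measure at most $Cr^d$ in $\ball(x,r)$. Replace $E\cap\ball(x,r)$ by the union of the sphere $\partial\ball(x,r)$ with the parts of $\Gamma$ and of this level set inside the ball. The new set spans $\Gamma$ by Lemma \ref{le:span}. Hence $\HM^d(E\cap\ball(x,r))\leq Cr^d$. The points of $\ball(x,r)$ within $4t$ of $\Gamma$ are covered by $C(r/t)^{d-1}$ balls of radius $t$. For the other points of $E$ we take a maximal $t$-separated subset and use the lower density bound. This proves (1).

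We claim that, uniformly for $y\in M$ and $s\leq1$ with $\ball(y,4s)\cap\Gamma=\emptyset$,
\begin{equation}\label{eq:small}
s^{-d}\HM^d\big(M\cap\ball(y,2s)\cap\{\rho\leq\lambda s\}\big)\to0\quad\text{as }\lambda\to0.
\end{equation}
Otherwise, rescale a sequence of counterexamples and pass to a limit. The limit has density $1$ outside a closed negligible set. Near a point of density $1$, Allard's theorem bounds the rescaled functions $\rho$ from below. Since the measures converge, the left side of \eqref{eq:small} tends to $0$ along the sequence, a contradiction.

Let $N(\lambda)$ be the least number such that, for all $x$ and $r\leq1$, the set $\{\rho\leq\lambda r\}\cap\ball(x,r)$ is covered by $N(\lambda)$ balls of radius $\lambda r$. By \eqref{eq:rho}, it suffices, up to a constant factor, to cover $E\cap\{\rho\leq2\lambda r\}\cap\ball(x,2r)$. Fix a small $\tau>0$ and let $\lambda\ll\tau$. By (1), the part within $\tau r$ of $\Gamma$ needs at most $C\tau^{1-d}(\tau/\lambda)^d$ balls. The remaining part lies in $C\tau^{-d}$ balls of radius $\tau r/10$ centered on it. By \eqref{eq:small} and the lower density bound, each of them needs $o(1)(\tau/\lambda)^d$ balls of radius $\lambda r$. Thus
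\[
\limsup_{\lambda\to0}\lambda^dN(\lambda)\leq C\tau.
\]
As $\tau$ is arbitrary, $N(\lambda)\leq\lambda^{-d}/2$ for some $\lambda<1$. Since $N(\lambda^k)\leq N(\lambda)^k$, we get (2).
\end{proof}

\begin{lemma}\label{le:retract}
There is a Lipschitz mapping $\Pi:\R^n\to\R^n$ such that $\Pi=\id$ on $\Sigma$, and $\Pi(x)\in E$ whenever $\dist(x,E)\leq\rho(x)/10$.
\end{lemma}
\begin{proof}
If $\dist(x,E)<\rho(x)/4$, the nearest point of $E$ is $x-\zeta(x)\nabla\zeta(x)$, with $\zeta$ as in the definition of $\rho(x)$. So $\zeta\nabla\zeta$ is well defined on this open set, has bounded derivative, and has length $\dist(x,E)$. Take a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/10]$ and to $0$ on $[1/5,\infty)$. On the open set put
\[
\Pi=\id-\chi\big(\dist(\cdot,E)/\rho\big)\,\zeta\nabla\zeta,
\]
and elsewhere put $\Pi=\id$. The derivative of $\Pi$ is bounded off $\Sigma$, and $|\Pi(x)-x|\leq\rho(x)\leq\dist(x,\Sigma)$. Hence $\Pi$ is Lipschitz.
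\end{proof}

\section{Bounds for the lifting}

At a point of $E\setminus\Sigma$ the function $\varphi$ has two one-sided limits $\varphi^-\leq\varphi^+$, and they differ by an integer. Sets defined by conditions on $\varphi^\pm$ are subsets of $E\setminus\Sigma$. We put $a(s)=\HM^d(\{\varphi=s\})$. By the coarea formula, $\int_\R a=\int|\nabla v|<\infty$. For all but countably many $s$, the sets $\{\varphi^\pm=s\}$ are negligible.

\begin{lemma}\label{le:compare}
For almost every $s\in\R$ and every integer $k\geq1$,
\begin{equation}\label{eq:shift}
\HM^d(\{\varphi^-<s<\varphi^+,\ \varphi^+-\varphi^-=k\})\leq a(s).
\end{equation}
For almost every $s>0$,
\begin{equation}\label{eq:fold}
\HM^d(\{|\varphi^-|>s,\ |\varphi^+|>s\})\leq a(s)+a(-s)+\int_{|t|>s}a(t)\,dt.
\end{equation}
\end{lemma}
\begin{proof}
Let $D\subseteq\R\setminus\Z$ have finite image in $\R/\Z$. Let $\vartheta:\R\setminus D\to\R$ be such that $\vartheta(t)-t$ is a locally constant integer. Put
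\[
W=\{\varphi^\pm\notin D,\ \vartheta(\varphi^+)=\vartheta(\varphi^-)\}.
\]
This set is relatively open in $E$ and misses the closure of $\varphi^{-1}(D)$. So $E'=(E\setminus W)\cup\varphi^{-1}(D)$ is compact. The function $\vartheta\circ\varphi$ extends across $W$ to a lifting on $\R^n\setminus E'$. By Lemma \ref{le:span} and the minimality of $E$,
\[
\HM^d(W)\leq\sum_{t\in D}a(t).
\]
For \eqref{eq:shift}, take $D=\{s\}$, with $\vartheta(t)=t$ for $t<s$ and $\vartheta(t)=t-k$ for $t>s$.

For \eqref{eq:fold}, fix $\xi\in(0,1)$ and let $D$ consist of $\pm s$ and the points of $\xi+\Z$ outside $[-s,s]$. Put $\vartheta(t)=t$ for $|t|<s$. For $|t|>s$, let $\vartheta(t)$ be the point of $(\xi,\xi+1)$ congruent to $t$ modulo $1$. For almost every $\xi$, the set $W$ contains almost all of the set in \eqref{eq:fold}. Now integrate over $\xi$.
\end{proof}

\begin{lemma}\label{le:hardy}
Every bounded set $\Theta$ of finite perimeter and sufficiently small volume satisfies
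\[
\int_\Theta|\nabla v|\leq\frac4{25}\Per(\Theta).
\]
\end{lemma}
\begin{proof}
Since $\Gamma$ has codimension two, $\Delta r_\Gamma\geq1/r_\Gamma-C$ in a tubular neighborhood. Let $\chi$ be a smooth cutoff function supported there and equal to $1$ near $\Gamma$. Apply the divergence theorem to the field $\min\{r_\Gamma/t,1\}\,\chi\nabla r_\Gamma$, whose length is at most $1$, and let $t\to0$. We get
\[
\int_\Theta\frac1{r_\Gamma}\leq\Per(\Theta)+C|\Theta|.
\]
By \eqref{eq:v} and the isoperimetric inequality,
\[
\int_\Theta|\nabla v|\leq\Big(\frac1{2\pi}+C|\Theta|^{1/n}\Big)\Per(\Theta).
\]
Finally, $1/(2\pi)<4/25$.
\end{proof}

Put $\gamma=8/5$. For $N\geq1$ we define
\[
\omega(t)=\min\{|t|,N\}^\gamma,\qquad\Psi(t)=\sgn(t)\,\omega(t).
\]

\begin{lemma}\label{le:elem}
If $x<y$ and $k=y-x$, then
\[
\Psi(y)-\Psi(x)\leq3\min\{\omega(x),\omega(y)\}+\frac{16}5\int_x^y\mathbf 1_{\{|t|<k\leq2|t|\}}\frac{\omega(t)}{|t|}\,dt.
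\]
\end{lemma}
\begin{proof}
By symmetry we may assume $y\geq|x|$. Put $\sigma=x/y$. We have $\omega(t)\geq\omega(y)(|t|/y)^\gamma$ for $|t|\leq y$, and we keep only the positive $t$ in the integral. After dividing by $\omega(y)$, it suffices to show that
\[
G:=(3+\sgn\sigma)|\sigma|^\gamma+2\Big(\min\{1,1-\sigma\}^\gamma-\max\{\sigma,\tfrac{1-\sigma}2\}^\gamma\Big)_+\geq1.
\]
If $\sigma\leq0$, convexity gives
\[
G=2|\sigma|^\gamma+2-2\Big(\frac{1+|\sigma|}2\Big)^\gamma\geq1.
\]
If $0<\sigma\leq1/3$, we use $2^\gamma\geq3$ and $\gamma\leq2$ to get
\[
G\geq4\sigma^2+\tfrac43(1-\sigma)^2=1+\tfrac13(4\sigma-1)^2.
\]
If $1/3\leq\sigma\leq1/2$, then $G\geq2\sigma^2+2(1-\sigma)^2\geq1$. If $\sigma\geq1/2$, then $G\geq4\sigma^2\geq1$.
\end{proof}

\begin{theorem}\label{thm:bv}
The function $|\varphi|^{8/5}$ has bounded variation in $\R^n$.
\end{theorem}
\begin{proof}
Put $\Theta_s=\{\varphi>s\}$ for $s>0$ and $\Theta_s=\{\varphi<s\}$ for $s<0$. These sets are bounded, and $|\Theta_s|\to0$ as $|s|\to\infty$. The essential boundary of $\Theta_s$ lies in $\{\varphi=s\}\cup\Sigma\cup\{\varphi^-\leq s\leq\varphi^+\}$. So for almost every $s$,
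\begin{equation}\label{eq:per}
\Per(\Theta_s)\leq a(s)+\HM^d(\{\varphi^-<s<\varphi^+\}).
\end{equation}
Consider
\[
J=\int_\R a\,\omega,\qquad J'=\int_\R a(t)\frac{\omega(t)}{|t|}\,dt,\qquad V=\int_\R|\omega'(s)|\Per(\Theta_s)\,ds.
\]
The first two are finite because $\omega$ is bounded. All constants below are independent of $N$. Note that $|\omega'(t)|\leq\gamma\,\omega(t)/|t|$.

Multiply \eqref{eq:fold} by $\omega'(s)$ and integrate over $s>0$. This gives
\[
\int_E\min\{\omega(\varphi^-),\omega(\varphi^+)\}\,d\HM^d\leq J+\gamma J'.
\]
Next multiply \eqref{eq:shift} by $\omega(s)/|s|$, sum over the integers $k\in(|s|,2|s|]$, and integrate over $s$. There are at most $|s|+1$ such integers. Hence
\[
\int_E\int_{\varphi^-}^{\varphi^+}\mathbf 1_{\{|s|<\varphi^+-\varphi^-\leq2|s|\}}\frac{\omega(s)}{|s|}\,ds\,d\HM^d\leq J+J'.
\]
By \eqref{eq:per}, Lemma \ref{le:elem} and these two inequalities,
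\begin{equation}\label{eq:V}
V\leq\gamma J'+\int_E\big(\Psi(\varphi^+)-\Psi(\varphi^-)\big)\,d\HM^d\leq\frac{31}5J+CJ'.
\end{equation}
On the other hand, Lemma \ref{le:hardy} applies to $\Theta_s$ for large $|s|$, so
\[
J=\int_\R|\omega'(s)|\int_{\Theta_s}|\nabla v|\,dx\,ds\leq C+\frac4{25}V\leq C+\frac{124}{125}J+CJ'.
\]
For any $s_1>0$ we have $J'\leq J/s_1+s_1^{\gamma-1}\int a$. Taking $s_1$ large, we find that $J$ and $J'$ are bounded independently of $N$. By \eqref{eq:V}, so is $V$.

By the coarea formula, $V$ bounds the total variation of $\omega\circ\varphi$. These functions are supported in a fixed ball, so they are also bounded in $L^1$. Let $N\to\infty$.
\end{proof}

From now on we put
\[
p=\frac d{d-1}\leq\frac32,\qquad\delta=\frac{\delta_0}{32}.
\]
The exponent $p$ arises as follows. A mapping of degree $m$ between $(d-1)$-spheres has Lipschitz constant of order at least $m^{1/(d-1)}$. To bring that constant back to $1$, one dilates the ball bounded by the source sphere to a volume of order $m^p$.

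\begin{corollary}\label{co:weight}
The measure $\nu=(1+|\varphi|)^p\rho^{-1-\delta}\,dx$ is finite on bounded sets.
\end{corollary}
\begin{proof}
Let $B$ be a large ball. Lemma \ref{le:cover} gives
\[
|\{\rho\leq t\}\cap\ball(x,r)|\leq Ct^{1+\delta_0}r^{d-\delta_0}\qquad(t\leq r\leq1).
\]
Summing over dyadic values of $t$, we see that the measure $\nu_0=\mathbf 1_B\rho^{-1}dx$ satisfies $\nu_0(\ball(x,r))\leq Cr^{n-1}$ for all balls, and that $\int\rho^{-\delta_0/2}d\nu_0<\infty$.

For a measure with this growth, the theorem of Meyers and Ziemer \cite{MZ} states that $\int|w|\,d\nu_0\leq C|Dw|(\R^n)$ for every compactly supported function $w$ of bounded variation. So $\int(1+|\varphi|)^{8/5}d\nu_0<\infty$ by Theorem \ref{thm:bv}. H\"older's inequality now gives
\[
\nu(B)\leq\Big(\int(1+|\varphi|)^{8/5}d\nu_0\Big)^{15/16}\Big(\int\rho^{-16\delta}d\nu_0\Big)^{1/16}<\infty.\qedhere
\]
\end{proof}

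\section{Approximation by polyhedral chains}

Let $s_*\in(-1,0)$ represent a regular value of $v$. Then $R=\Gamma\cup v^{-1}(s_*)$ is a smooth compact oriented hypersurface with boundary $\Gamma$. On $\R^n\setminus R$ there is a lifting $\psi$ with values in $(s_*,s_*+1)$, and it vanishes near infinity.

By Whitehead's triangulation theorem \cite[\S10]{Munkres}, a bi-Lipschitz homeomorphism of $\R^n$ carries $(R,\Gamma)$ onto a pair of finite simplicial complexes with rational vertices. We transport all our objects by this homeomorphism and keep their names. The function $\rho$ is still Lipschitz, and $|\nabla v|\leq C/\rho$. The statements \eqref{eq:rho}, Lemma \ref{le:cover}, Lemma \ref{le:retract} and Corollary \ref{co:weight} remain true with other constants.

We identify integer valued functions with $n$-chains. We orient $\R^n$ so that the chain $R$, with $\partial R=\Gamma$, satisfies
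\begin{equation}\label{eq:local}
R+\partial(\tilde\varphi-\psi)=0\quad\text{on every open set where }\tilde\varphi\text{ is a lifting}.
\end{equation}

\subsection{A chain on Whitney cubes}

Fix a small $\eta>0$. The \emph{Whitney cubes} are the maximal closed dyadic cubes $Q$ with $\diam Q\leq\eta\inf_Q\rho$. They form a locally finite tiling of $\R^n\setminus\Sigma$, and on each of them $\rho$ is comparable to the side. Let $Z$ be the union of the Whitney cubes which meet $E$. By Lemma \ref{le:retract}, we can choose $\eta$ so that
\begin{equation}\label{eq:Z}
\Pi(Z)\subseteq E.
\end{equation}

In each Whitney cube $Q$, choose a point outside $E$ where $|\varphi|$ is at most its average over $Q$. Let $\varphi_Q$ be the lifting near $Q$ which agrees with $\varphi$ at that point. Define $u=\varphi_Q-\psi$ in the interior of $Q$, off $R$.

\begin{lemma}\label{le:u}
The function $u$ is integer valued and has bounded support. On each Whitney cube $Q$,
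\[
|u|\leq\frac C{|Q|}\int_Q(1+|\varphi|).
\]
In $\R^n\setminus\Sigma$, the locally finite polyhedral chain $T=R+\partial u$ is supported in $Z$.
\end{lemma}
\begin{proof}
The oscillation of $\varphi_Q$ on $Q$ is bounded, because $|\nabla v|\leq C/\rho$. This gives the estimate. On a Whitney cube which misses $E$ we have $\varphi_Q=\varphi$. So $u$ vanishes near infinity, and $T=0$ outside $Z\cup\Sigma$ by \eqref{eq:local}.
\end{proof}

Let $\varepsilon$ be a small negative power of $2$, to be fixed in Section 5, and put $r_j=\varepsilon^j$. From now on the constants $C$ do not depend on $\varepsilon$. The constants $C_\varepsilon$ may depend on $\varepsilon$, but not on $j$ or on the cubes considered.

Choose a finite set $\Xi\subseteq\Z^n$, containing twice each coordinate vector, so that every simplex of $R$ is a union of cells of the arrangement of hyperplanes
\[
\{x:\xi\cdot x=k\},\qquad\xi\in\Xi,\ k\in\Z.
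\]
This is possible because $R$ is rational. Let $\mathcal K_j$ be the cell complex of this arrangement, dilated by $r_j$. It is invariant under $r_j\Z^n$, and $\mathcal K_{j+1}$ refines it.

For $j\geq1$, a \emph{node of level $j$} is a closed dyadic cube of side $r_j$ which is not strictly contained in a Whitney cube. Let $\Omega_j$ be the union of these nodes. For small $\varepsilon$ each level is finite, and
\[
\Sigma\subseteq\Omega_{j+1}\subseteq\Omega_j\subseteq\{\rho\leq Cr_j\}.
\]
Let $u_j$ equal $u$ outside $\Omega_j$ and $0$ in $\Omega_j$. Then $T_j=R+\partial u_j$ is a finite chain of $\mathcal K_j$. It has boundary $\Gamma$ and agrees with $T$ outside $\Omega_j$. We put
\[
S_j=T_j\mr\Omega_j,\qquad\theta_j=T\mr(\Omega_j\setminus\Omega_{j+1}),\qquad w_j=u_j-u_{j+1},
\]
and $\theta_0=T\mr(\R^n\setminus\Omega_1)$. All the $\theta_j$ are supported in $Z$. Since $T_j-T_{j+1}=\partial w_j$, we have
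\begin{equation}\label{eq:tele}
\Gamma=\partial\theta_0+\partial S_1,\qquad S_j=\theta_j+S_{j+1}+\partial w_j\quad(j\geq1).
\end{equation}

\subsection{A tree with small boundaries}

Let $\alpha$ be a node of level $j$, with center $x_\alpha$, and put $P_\alpha=10\alpha$. Two distinct nodes $\alpha,\alpha'$ of the same level are \emph{neighbors} if $P_\alpha\cap P_{\alpha'}\neq\emptyset$. A node has at most $C$ neighbors.

On $P_\alpha$ we have $\rho\leq Cr_j$. So there is $\Lambda\geq1$, independent of $\varepsilon$, such that $\Lambda P_\alpha$ contains every Whitney cube which meets $P_\alpha$. Let $m_\alpha$ be $1$ plus the maximum of $|u|$ on the Whitney cubes of side at least $r_{j+1}$ which meet $P_\alpha$; if there are none, let $m_\alpha=1$. We define two lengths by
\[
\ell_\alpha^d=r_j^\delta\,\nu(\Lambda P_\alpha),\qquad L_\alpha^d=r_j^\delta\,\nu(3\Lambda P_\alpha).
\]
They are finite by Corollary \ref{co:weight}. Let $\mathcal N(\alpha)$ be the set of nodes $\beta$ of level $j+1$ with $\|x_\beta-x_\alpha\|_\infty\leq3r_j$.

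\begin{lemma}\label{le:size}
For small $\varepsilon$ we have $\ell_\alpha\leq L_\alpha$, and $\ell_{\alpha'}\leq L_\alpha$ for every neighbor $\alpha'$ of $\alpha$. Moreover,
\begin{gather}
r_j\,m_\alpha^{1/(d-1)}\leq C_\varepsilon\,\ell_\alpha,\label{eq:m}\\
\#\mathcal N(\alpha)\leq C\varepsilon^{-d},\qquad\sum_{\beta\in\mathcal N(\alpha)}L_\beta^d\leq C\varepsilon^\delta\ell_\alpha^d.\label{eq:pack}
\end{gather}
\end{lemma}
\begin{proof}
The first assertions follow from $\Lambda P_{\alpha'}\subseteq3\Lambda P_\alpha$.

If $m_\alpha>1$, let $Q$ be a Whitney cube which realizes the maximum in its definition. The side of $Q$ lies between $r_{j+1}$ and $Cr_j$. By Lemma \ref{le:u} and Jensen's inequality,
\[
m_\alpha^p\,r_j^{d-\delta}\leq C_\varepsilon\,\nu(Q)\leq C_\varepsilon\,\nu(\Lambda P_\alpha).
\]
If $m_\alpha=1$, the same bound follows from $\rho\leq Cr_j$ on $P_\alpha$. Since $p/d=1/(d-1)$, this is \eqref{eq:m}.

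Each $\beta\in\mathcal N(\alpha)$ lies within $Cr_{j+1}$ of $E$, so Lemma \ref{le:cover}(1) bounds their number. The cubes $3\Lambda P_\beta$ have bounded overlap and lie in $\Lambda P_\alpha$, which gives the last inequality.
\end{proof}

Fix a linear order on each level. We now assign a parent of level $j$ to each node of level $j+1$. For neighbors $\alpha,\alpha'$, we denote by $\mathcal P(\alpha,\alpha')$ the set of pairs $(\beta,\beta')$ of neighbors such that $\beta$ is a child of $\alpha$ and $\beta'$ is a child of $\alpha'$.

\begin{lemma}\label{le:tree}
The parents can be chosen so that every child $\beta$ of $\alpha$ belongs to $\mathcal N(\alpha)$, whence $P_\beta\subseteq P_\alpha$, and so that for all neighbors $\alpha<\alpha'$,
\begin{equation}\label{eq:thin}
\sum_{(\beta,\beta')\in\mathcal P(\alpha,\alpha')}(\ell_\beta+\ell_{\beta'})^{d-1}\leq C\varepsilon^{\delta/p}\ell_\alpha^{d-1}.
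\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:pack} and H\"older's inequality,
\[
\sum_{\beta\in\mathcal N(\alpha)}\ell_\beta^{d-1}\leq C\varepsilon^{-1}\varepsilon^{\delta/p}\ell_\alpha^{d-1}.
\]
For $t\in[1,2]$, let the \emph{shell} of radius $t$ be the set of nodes $\beta$ of level $j+1$ such that $\|x_\beta-x_\alpha\|_\infty$ differs from $tr_j$ by at most $10r_{j+1}$. It is contained in $\mathcal N(\alpha)$. A given $\beta$ belongs to it for a set of $t$ of length at most $20\varepsilon$. So there is $t_\alpha\in[1,2]$ for which the sum of $\ell_\beta^{d-1}$ over the shell is at most $C\varepsilon^{\delta/p}\ell_\alpha^{d-1}$.

Let the parent of $\beta$ be the first node $\alpha$ with $\|x_\beta-x_\alpha\|_\infty\leq t_\alpha r_j$. There is one, because $\beta$ is contained in a node of level $j$. If $\alpha<\alpha'$ and $(\beta,\beta')\in\mathcal P(\alpha,\alpha')$, then
\[
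\|x_\beta-x_\alpha\|_\infty\leq t_\alpha r_j<\|x_{\beta'}-x_\alpha\|_\infty,\qquad\|x_\beta-x_{\beta'}\|_\infty\leq10r_{j+1}.
\]
Thus both $\beta$ and $\beta'$ are in the chosen shell of $\alpha$. Each node has at most $C$ neighbors, and \eqref{eq:thin} follows.
\end{proof}

Since $P_\beta\subseteq P_\alpha$, the parents of two neighbors are either neighbors or equal. Below, $\sum_\beta$ runs over the children of $\alpha$, and $\sum_{\alpha'}$ over its neighbors.

Assign each relatively open face of each node of level $j$ to one node which contains it. This partitions $\Omega_j$. Let $a_\alpha$, $\theta_\alpha$ and $w_\alpha$ be the restrictions of $S_j$, $\theta_j$ and $w_j$ to the part assigned to $\alpha$. Then $a_\alpha$ is a chain of $\mathcal K_j$ in $\alpha$, with coefficients bounded by $Cm_\alpha$.

\begin{lemma}\label{le:b}
For neighbors $\alpha,\alpha'$ of level $j$, there are $d$-chains $b_{\alpha\alpha'}=-b_{\alpha'\alpha}$ of $\mathcal K_{j+1}$, supported in $P_\alpha\cap P_{\alpha'}$ and with coefficients bounded by $Cm_\alpha$, such that
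\begin{equation}\label{eq:b}
a_\alpha-\sum_\beta a_\beta-\sum_{\alpha'}b_{\alpha\alpha'}=\theta_\alpha+\partial w_\alpha.
\end{equation}
\end{lemma}
\begin{proof}
Put $e_\alpha=a_\alpha-\sum_\beta a_\beta-\theta_\alpha-\partial w_\alpha$. This chain is supported in $P_\alpha$. By \eqref{eq:tele}, the sum of the $e_\alpha$ over level $j$ is zero.

For each $d$-cell $\tau$ which occurs in one of them, select a node $\alpha_0$ with $e_{\alpha_0}(\tau)\neq0$. For every other node $\alpha$ with $e_\alpha(\tau)\neq0$, put
\[
b_{\alpha\alpha_0}(\tau)=-b_{\alpha_0\alpha}(\tau)=e_\alpha(\tau).
\]
Let all remaining coefficients be zero. Then $\sum_{\alpha'}b_{\alpha\alpha'}=e_\alpha$, which is \eqref{eq:b}. The coefficient of $\tau$ in any $e_{\alpha'}$ involves only $R$ and the values of $u_j$ and $u_{j+1}$ next to $\tau$. So it is bounded by $Cm_\alpha$ whenever $\tau\subseteq P_\alpha$.
\end{proof}

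\section{Infinite sums of spheres}

Let $I=[-1/2,1/2]$. By a \emph{sphere} we mean a Lipschitz mapping $h$ on $I^{d-1}$ which is constant outside $\frac12I^{d-1}$. The constant value is its base point. We also regard $h$ as a mapping on $\partial I^d$, by placing it on one face and using the base point on the other faces. We write $-h$ for $h$ composed with the reflection in the first coordinate.

Let $h_1,\dots,h_k$ be spheres in $\R^n$ and let $x\in\R^n$. Let $J_1,\dots,J_k$ be cubes whose doubles are disjoint and lie in $\frac12I^{d-1}$. The \emph{sum} of the $h_i$ at $x$ is the following sphere. On $J_i$ it is $h_i$, rescaled. On $2J_i\setminus J_i$ it runs radially along the segment from the base point of $h_i$ to $x$. Elsewhere it equals $x$. Since $d-1\geq2$, the segments do not contribute to the homology class of a sum.

In the next lemma, $K$ denotes either a compact connected oriented $d$-manifold or the cone over a closed connected oriented $(d-1)$-manifold, possibly with finitely many disjoint open cubes removed from its interior. All manifolds are smooth or piecewise linear.

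\begin{lemma}\label{le:top}
Let $Y$ be a $(d-2)$-connected finite polyhedral complex. There is a constant $C_Y$ such that the following hold.
\begin{enumerate}
\item[(1)] A cellular $(d-1)$-cycle with coefficients bounded by $m\geq1$ is represented by a sphere in $Y$, based at any given vertex, with Lipschitz constant at most $C_Ym^{1/(d-1)}$.
\item[(2)] A null homologous sphere in $Y$ with Lipschitz constant at most $L$, where $L\geq1$, extends to a mapping $I^d\to Y$ with Lipschitz constant at most $C_YL$.
\item[(3)] A Lipschitz mapping $\partial K\to Y$ which sends the fundamental class to zero has a Lipschitz extension $K\to Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $d\geq3$, the space $Y$ is simply connected, and $\pi_{d-1}(Y)=H_{d-1}(Y)$ by the Hurewicz theorem.

For (1), represent a basis of the group of cycles by fixed spheres. The given cycle is a combination of at most $C_Ym$ of these, counted with repetition. Place them on the cubes of a grid of mesh comparable to $m^{-1/(d-1)}$.

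Statement (2) is a case of the linear homotopy theorem of Chambers, Dotterrer, Manin and Weinberger \cite[Theorem B]{CDMW}. That theorem concerns a finite $k$-complex $X$ and a finite complex $Y$ which is rationally equivalent, through dimension $k$, to a product of simply connected Eilenberg--MacLane spaces. It says that two homotopic $L$-Lipschitz mappings $X\to Y$ are joined by a $C(X,Y)L$-Lipschitz homotopy $X\times[0,1]\to Y$. We apply it with $X=\partial I^d$ and $k=d-1$. Through this dimension, $Y$ is equivalent to $K(\pi_{d-1}(Y),d-1)$.

In (3), the only obstruction to a continuous extension lies in
\[
H^d(K,\partial K;\pi_{d-1}(Y))\cong H_{d-1}(Y),
\]
and it is the image of the fundamental class of $\partial K$. Embed $Y$ as a Lipschitz neighborhood retract in a Euclidean space. Approximate a continuous extension by a Lipschitz mapping with the same boundary values, and retract it to $Y$.
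\end{proof}

\begin{lemma}\label{le:packing}
For each $k$ there is $c_k>0$ with the following property. If finitely many numbers $s_i\geq\varepsilon^2$ satisfy $\sum s_i^k\leq c_k$, there are cubes $J_i$ of side at least $s_i$ whose doubles are disjoint and lie in $\frac12I^k$. The configuration can be taken from a finite list which depends only on $k$ and $\varepsilon$.
\end{lemma}
\begin{proof}
Round each $s_i$ up to a power of $2$, and multiply by $4$. If $c_k$ is small, dyadic cubes with these sides can be placed in $[0,1/4]^k$ with disjoint interiors, by treating them in order of decreasing size. Let the $J_i$ be the concentric cubes of one quarter of the side.
\end{proof}

The $(d-1)$-skeleton of a convex subcomplex of $\mathcal K_j$ is $(d-2)$-connected. Up to translation and dilation by $r_j$, only finitely many complexes occur in the following two choices. So Lemma \ref{le:top}(1) and \eqref{eq:m} provide:
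\begin{itemize}
\item for each node $\alpha$ of level $j$, a sphere $A_\alpha$ in the $(d-1)$-skeleton of $\mathcal K_j$ inside $P_\alpha$, based at $x_\alpha$ and representing $\partial a_\alpha$;
\item for neighbors $\alpha,\alpha'$, spheres $B_{\alpha\alpha'}=-B_{\alpha'\alpha}$ in the $(d-1)$-skeleton of $\mathcal K_{j+1}$ inside $P_\alpha\cap P_{\alpha'}$, based at a corner $x_{\alpha\alpha'}$ of this box and representing $\partial b_{\alpha\alpha'}$.
\end{itemize}
The coefficients of $b_{\alpha\alpha'}$ are bounded by $C\min\{m_\alpha,m_{\alpha'}\}$, so we can arrange that
\begin{equation}\label{eq:AB}
\Lip A_\alpha\leq C_\varepsilon\ell_\alpha,\qquad\Lip B_{\alpha\alpha'}\leq C_\varepsilon\ell_\alpha.
\end{equation}

We now fix $\varepsilon$. We take it so small that \eqref{eq:pack} gives $L_\beta\leq L_\alpha$ for children, and that Lemma \ref{le:packing} applies to the following two families of numbers, each with one more term $\varepsilon^2$ adjoined:
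\begin{align}
&\max\{\varepsilon^2,(\ell_\beta+\ell_{\beta'})/\ell_\alpha\},\quad(\beta,\beta')\in\mathcal P(\alpha,\alpha'),\ \alpha<\alpha',&&k=d-1;\label{eq:s1}\\
&\max\{\varepsilon^2,L_\beta/L_\alpha\},\quad\beta\text{ a child of }\alpha,&&k=d.\label{eq:s2}
\end{align}
This is possible. Indeed, by \eqref{eq:pack} and \eqref{eq:thin}, the sums of the $k$-th powers are at most $C(\varepsilon^{d-2}+\varepsilon^{\delta/p})$ and $C(\varepsilon^d+\varepsilon^\delta)$ respectively.

\begin{proposition}\label{prop:h}
For all neighbors $\alpha,\alpha'$ there are spheres $h_{\alpha\alpha'}=-h_{\alpha'\alpha}$ in $P_\alpha\cap P_{\alpha'}$ with negligible image and with $\Lip h_{\alpha\alpha'}\leq C_\varepsilon L_\alpha$. The sphere $h_{\alpha\alpha'}$ is a sum at $x_{\alpha\alpha'}$ of $B_{\alpha\alpha'}$ and of the spheres $h_{\beta\beta'}$, $(\beta,\beta')\in\mathcal P(\alpha,\alpha')$. The configurations of cubes in these sums belong to a finite list.
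\end{proposition}
\begin{proof}
For each pair $\alpha<\alpha'$, choose cubes by Lemma \ref{le:packing} and \eqref{eq:s1}, reserving the additional cube for $B_{\alpha\alpha'}$. Fix a level $i$. At that level let $h^i_{\alpha\alpha'}$ be the constant $x_{\alpha\alpha'}$. At the lower levels define $h^i_{\alpha\alpha'}$ successively by the stated sum for $\alpha<\alpha'$, and put $h^i_{\alpha'\alpha}=-h^i_{\alpha\alpha'}$. By convexity, these spheres lie in $P_\alpha\cap P_{\alpha'}$.

Let $\alpha<\alpha'$ have level $j<i$. The segments in the sum have length at most $Cr_j$, and the cubes have side at least $\varepsilon^2$. By \eqref{eq:m} and \eqref{eq:AB}, outside the cubes reserved for the $h^i_{\beta\beta'}$ the derivative of $h^i_{\alpha\alpha'}$ is at most $H\ell_\alpha$. Here $H$ does not depend on $i$ or on the nodes. We claim that
\[
\Lip h^i_{\alpha\alpha'}\leq H\ell_\alpha,
\]
with this same constant $H$. By descending induction on the level, $\Lip h^i_{\beta\beta'}\leq H(\ell_\beta+\ell_{\beta'})$. This sphere is placed on a cube of side at least $(\ell_\beta+\ell_{\beta'})/\ell_\alpha$, so after rescaling its Lipschitz constant is at most $H\ell_\alpha$. The claim follows, because $I^{d-1}$ is convex.

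The mappings $h^i_{\alpha\alpha'}$ and $h^{i+1}_{\alpha\alpha'}$ differ only on the cubes of level $i$. On each of these cubes, both take values in one box of diameter at most $Cr_i$. So the sequence converges uniformly. The limits are sums of the required form, and Lemma \ref{le:size} gives the Lipschitz bound for both orders of a pair.

A point which lies in cubes of every level is sent into $\bigcap_i\{\rho\leq Cr_i\}=\Sigma$. Every other point is sent into one of countably many segments and $(d-1)$-cells. Hence the image is negligible.
\end{proof}

For each node $\alpha$ we define two spheres in $P_\alpha$, as sums at $x_\alpha$:
\begin{equation}\label{eq:g}
G_\alpha=A_\alpha-\sum_{\alpha'}h_{\alpha\alpha'},\qquad
D_\alpha=A_\alpha-\sum_{\alpha'}B_{\alpha\alpha'}-\sum_\beta A_\beta.
\end{equation}
We use configurations of cubes which depend only on the number of terms. Both spheres then have Lipschitz constant at most $C_\varepsilon L_\alpha$. The sphere $D_\alpha$ lies in a finite polyhedron but may have large degree. The next proof shows that $G_\alpha$ is obtained from $D_\alpha$ and the $G_\beta$ by a rearrangement of bounded complexity.

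\begin{proposition}\label{prop:F}
For every node $\alpha$, the sphere $G_\alpha$ has a Lipschitz extension $F_\alpha:I^d\to P_\alpha$ such that $F_\alpha(I^d)\setminus Z$ is negligible.
\end{proposition}
\begin{proof}
\emph{Step 1: filling $D_\alpha$.} Let $j$ be the level of $\alpha$. Take a triangulation of $P_\alpha$ which refines $\mathcal K_{j+1}$ and in which the segments used in $D_\alpha$ are subcomplexes. Let $Y$ be the union of its $(d-1)$-skeleton and $\spt\theta_\alpha$. This complex is $(d-2)$-connected and contains the image of $D_\alpha$. All base points lie in $\frac12r_{j+1}\Z^n$. So, up to translation and dilation by $r_j$, we can take $Y$ from a finite list.

By \eqref{eq:b}, the sphere $D_\alpha$ represents the cycle $\partial\theta_\alpha$, which bounds in $Y$. Apply Lemma \ref{le:top}(2) after dilating by $1/r_j$, and recall that $r_j\leq C_\varepsilon L_\alpha$. We obtain an extension
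\[
\bar D_\alpha:I^d\to Y,\qquad\Lip\bar D_\alpha\leq C_\varepsilon L_\alpha.
\]
Its image lies in $Z$, apart from a negligible set.

\medskip
\emph{Step 2: a finite model.} Consider the spheres
\begin{equation}\label{eq:list}
A_\alpha,\qquad B_{\alpha\alpha'},\qquad A_\beta,\qquad h_{\beta\beta'},
\end{equation}
where $\alpha'$ is a neighbor of $\alpha$, $\beta$ is a child of $\alpha$, and $\beta'$ is any neighbor of $\beta$. If both $\beta$ and $\beta'$ are children of $\alpha$, we list only one of $h_{\beta\beta'}$ and $h_{\beta'\beta}$. There are at most $C_\varepsilon$ spheres in this list. They all lie in $P_\alpha$ and have Lipschitz constants at most $C_\varepsilon L_\alpha$.

Take an abstract simplex with one vertex for each of the base points $x_\alpha$, $x_{\alpha\alpha'}$, $x_\beta$, $x_{\beta\beta'}$. Let $X_\alpha$ be its $(d-1)$-skeleton, with one copy of $S^{d-1}$ attached at the appropriate vertex for each member of \eqref{eq:list}. This is a $(d-2)$-connected finite polyhedron.

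Fix a Lipschitz mapping $\kappa:I^{d-1}\to S^{d-1}$ of degree one which collapses the boundary to a point, is injective in the interior, and is bi-Lipschitz on $\frac34I^{d-1}$. Every sphere $h$ can be written as $\hat h\circ\kappa$ with $\Lip\hat h\leq C\Lip h$. Define
\[
\iota:X_\alpha\to P_\alpha
\]
to be affine on the simplices and equal to $\hat h$ on the copy of $S^{d-1}$ which belongs to $h$. Then $\Lip\iota\leq C_\varepsilon L_\alpha$, and the image of $\iota$ is negligible.

Expand each $h_{\alpha\alpha'}$ once, by Proposition \ref{prop:h}. Then $G_\alpha$, $D_\alpha$ and the $G_\beta$ are made of segments between base points and of members of \eqref{eq:list}, possibly reflected. Replace the segments by edges of $X_\alpha$, and the members of \eqref{eq:list} by $\kappa$. This gives spheres $\tilde G_\alpha$, $\tilde D_\alpha$, $\tilde G_\beta$ in $X_\alpha$ whose compositions with $\iota$ are the original spheres. In $H_{d-1}(X_\alpha)$,
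\begin{align*}
[\tilde G_\alpha]&=[A_\alpha]-\sum_{\alpha'}[B_{\alpha\alpha'}]-\sum_{\alpha'}\ \sum_{(\beta,\beta')\in\mathcal P(\alpha,\alpha')}[h_{\beta\beta'}],\\
\sum_\beta[\tilde G_\beta]&=\sum_\beta[A_\beta]-\sum_\beta\ \sum_{\beta'\text{ neighbor of }\beta}[h_{\beta\beta'}].
\end{align*}
In the last double sum, the terms for which $\beta'$ is also a child of $\alpha$ cancel in pairs. The remaining terms are exactly those of the double sum in the first line. Therefore
\begin{equation}\label{eq:hom}
[\tilde G_\alpha]=[\tilde D_\alpha]+\sum_\beta[\tilde G_\beta].
\end{equation}

By Lemma \ref{le:packing} and \eqref{eq:s2}, choose disjoint cubes $J_\beta\subseteq I^d$ of side at least $L_\beta/L_\alpha$, and one more cube $J_0$ of side at least $\varepsilon^2$. Let $K_\alpha$ be $I^d$ with their interiors removed. By \eqref{eq:hom} and Lemma \ref{le:top}(3), there is a Lipschitz mapping $K_\alpha\to X_\alpha$ which equals $\tilde G_\alpha$ on $\partial I^d$, and equals the rescaled $\tilde D_\alpha$ and $\tilde G_\beta$ on $\partial J_0$ and $\partial J_\beta$.

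The polyhedron $X_\alpha$, the domain $K_\alpha$ and these boundary values depend only on combinatorial data from a finite list. In particular they do not depend on the coefficients of the chains. We choose one extension for each member of the list, so the Lipschitz constants are at most $C_\varepsilon$.

Compose this extension with $\iota$, and fill $J_0$ with the rescaled $\bar D_\alpha$. We get a mapping
\[
\Phi_\alpha:I^d\setminus\bigcup_\beta\operatorname{int}J_\beta\to P_\alpha
\]
with boundary values $G_\alpha$ and $G_\beta$. Its image lies in $Z$ apart from a negligible set. Its derivative is bounded by $H'L_\alpha$, with $H'$ independent of $\alpha$.

\medskip
\emph{Step 3: the limit.} Fix a level $i$. For a node $\alpha$ of that level, let $F^i_\alpha$ be the conical extension of $G_\alpha$ with vertex $x_\alpha$. After increasing $H'$ once, we have $\Lip F^i_\alpha\leq H'L_\alpha$. At the lower levels, let $F^i_\alpha$ be $\Phi_\alpha$ with each cube $J_\beta$ filled by the rescaled $F^i_\beta$. Since $J_\beta$ has side at least $L_\beta/L_\alpha$, descending induction gives
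\[
\Lip F^i_\alpha\leq H'L_\alpha,\qquad F^i_\alpha(I^d)\subseteq P_\alpha.
\]
As in Proposition \ref{prop:h}, we have $\|F^{i+1}_\alpha-F^i_\alpha\|_\infty\leq Cr_i$. The uniform limit $F_\alpha$ is Lipschitz and extends $G_\alpha$. A point which lies in cubes of every level is sent into $\Sigma$. Every other point is sent into the image of one of the countably many mappings $\Phi_\beta$. So $F_\alpha(I^d)\setminus Z$ is negligible.
\end{proof}

\section{Solutions of Plateau's problem}

\begin{proposition}\label{prop:main}
Let $K$ and $z$ be as in Theorem \ref{thm:param}. Alternatively, let $\Gamma$ be connected, let $K$ be the cone over $\Gamma$, and let $z=\id$. Then $z$ has a Lipschitz extension $f:K\to\R^n$ such that $f(K)\setminus E$ is negligible.
\end{proposition}
\begin{proof}
We work in the coordinates of Section 4, and $\alpha$ denotes a node of level $1$. Triangulate a large cube so that the triangulation refines $\mathcal K_1$ and contains the segments used in the sums $G_\alpha$. Let $Y$ be the union of its $(d-1)$-skeleton and $\spt\theta_0$, with one copy of $S^{d-1}$ attached at $x_{\alpha\alpha'}$ for each pair of neighbors $\alpha<\alpha'$. This polyhedron is $(d-2)$-connected and contains $\Gamma$.

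Let $\iota:Y\to\R^n$ be the inclusion on the first part, and $\hat h_{\alpha\alpha'}$ on the attached spheres. It is Lipschitz, and $\iota(Y)\setminus Z$ is negligible. As before, $G_\alpha=\iota\circ\tilde G_\alpha$ for a sphere $\tilde G_\alpha$ in $Y$. In the sum of their classes the attached spheres cancel in pairs. By \eqref{eq:tele},
\[
\sum_\alpha[\tilde G_\alpha]=\sum_\alpha[\partial a_\alpha]=[\partial S_1]=[\Gamma]\quad\text{in }H_{d-1}(Y).
\]
Remove from $K$ one open cube for each $\alpha$. By Lemma \ref{le:top}(3), the rest of $K$ has a Lipschitz mapping to $Y$ with boundary values $z$ and $\tilde G_\alpha$. Compose it with $\iota$, and fill the cubes with the mappings $F_\alpha$ of Proposition \ref{prop:F}. The result is a Lipschitz extension $f_0$ of $z$ such that $f_0(K)\setminus Z$ is negligible.

Put $f=\Pi\circ f_0$. The mapping $\Pi$ is Lipschitz, fixes $\Gamma$, and sends $Z$ into $E$ by \eqref{eq:Z}. So $f$ has the required properties. They are preserved when we return to the original coordinates.
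\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:param}]
Let $g$ be as in the statement. Its boundary values represent the fundamental class of $\Gamma$, so this class vanishes in $g(K)\cup\Gamma$. Hence $g(K)\cup\Gamma\in\cc(\Gamma)$. Since $\Gamma$ is negligible, $\HM^d(g(K))\geq\mu(\Gamma)$. The mapping $f$ of Proposition \ref{prop:main} satisfies $\HM^d(f(K))\leq\HM^d(E)=\mu(\Gamma)$, so equality holds for it. If $K=E_0$ is a hypersurface and $z=\id$, then $(1-t)\id+tf$ is a sliding deformation, and it is therefore a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sliding}]
Apply Proposition \ref{prop:main} to the cone over $\Gamma$. We obtain a Lipschitz mapping $f:\Gamma\times[0,1]\to\R^n$ with $f(\cdot,0)=\id$ and with $f(\cdot,1)$ equal to a constant $x_0$. Its image has measure at most $\mu(\Gamma)$. Let $q$ be the nearest point projection onto $\Gamma$, defined on a closed tubular neighborhood of radius $r_0$. Put
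\[
F(x)=\begin{cases}
f\big(q(x),r_\Gamma(x)/r_0\big),&r_\Gamma(x)\leq r_0,\\
x_0,&r_\Gamma(x)\geq r_0.
\end{cases}
\]
Then $F$ is Lipschitz, $F|_\Gamma=\id$, and $\HM^d(F(\R^n))\leq\mu(\Gamma)$.

Let $E_0\in\cc(\Gamma)$, and let $g_t$ be any sliding deformation of $E_0$. The restriction of $g_1$ to $\Gamma$ is homotopic to the identity within $\Gamma$, so it preserves the fundamental class. By the functoriality of \v{C}ech homology, $g_1(E_0)\cup\Gamma\in\cc(\Gamma)$. Thus $\HM^d(g_1(E_0))\geq\mu(\Gamma)$. This applies in particular to $g_t=(1-t)\id+tF$, and we get
\[
\mu(\Gamma)\leq\HM^d(F(E_0))\leq\HM^d(F(\R^n))\leq\mu(\Gamma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:all}]
The cycle $\Gamma$ bounds a singular chain in $f(K)$, and every compact set in which it bounds belongs to $\cc(\Gamma)$. This proves the first statement. Since $f$ is Lipschitz, $f_\sharp[K]$ is an integral current with boundary $\Gamma$, and its size is at most $\HM^d(f(K))=\mu(\Gamma)$. By \cite[Corollary 1.3]{FFL}, the infimum of the size among integral currents with boundary $\Gamma$ equals $\mu(\Gamma)$.
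\end{proof}

\end{document}
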